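\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\One}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\lsim}{\lesssim}
\newcommand{\lapp}{\lessapprox}
\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\Impt}{\operatorname{Im}}
\newcommand{\Rept}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Delocalization to the exponential scale]{Delocalization to the scale $\exp(n^{1-\eps})$ for the two-dimensional $n$-orbital Anderson model with Cauchy disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

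\begin{document}
\begin{abstract}
We study the Anderson model on $\Z^2$ with $n$ orbitals per site and a real symmetric Cauchy potential. Its conductance is of order $n$, and scaling theory predicts a localization length $e^{\Theta(n)}$. We prove the lower bound with the predicted exponent. For every $\eps>0$, most eigenfunctions are spread over a length $\exp(n^{1-\eps})$, and wave packets spread at least diffusively, up to a power of $n$, until time $\exp(n^{1-\eps})$. The best earlier bound for a model of this type is $\exp(n^{1/2-\eps})$, for Gaussian band matrices, where the uniform local law is known to fail beyond that scale. The proof reveals the potential one scattering channel at a time, in an order supplied by the Kadison--Singer theorem, and propagates an $\ell^4$ estimate for waves with sparse sources.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the operator
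\begin{equation}\label{eq:model}
H=\Delta+\lambda V\qquad\text{on }\ell^2(\Z^2;\mathbb C^n).
\end{equation}
Here $(\Delta\psi)(a)=\sum_{b\sim a}\psi(b)$, $\lambda>0$, and $(V\psi)(a)=V_a\psi(a)$. The $V_a$ are independent real symmetric $n\times n$ matrices with the Cauchy density $c_n\det(1+V_a^2)^{-(n+1)/2}$. For $n=1$ this is Anderson's model \cite{And} with the disorder considered by Lloyd \cite{Ll}. Models with $n$ orbitals go back to Wegner \cite{We}.

Two is the critical dimension for localization. For a system with time reversal symmetry and large conductance $g$, scaling theory \cite{AALR} makes two predictions.
\begin{itemize}
\item \emph{Localization:} all eigenfunctions are localized.
\item \emph{An exponentially long metallic regime:} the conductance drops by $O(1)$ each time the length doubles. The localization length is therefore $e^{\Theta(g)}$, and transport is diffusive until time $e^{\Theta(g)}$.
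\end{itemize}
One has $g\asymp\lambda^{-2}$ for the scalar model with weak Gaussian disorder, $g\asymp W^2$ for band matrices of width $W$, and $g\asymp n$ for \eqref{eq:model}. We prove the lower bounds in the second prediction for \eqref{eq:model}, with $g^{1-\eps}$ in place of $g$.

In the three theorems below, $\lambda,E_0>0$ and $\eps\in(0,1)$ are arbitrary, the constants $c,C>0$ depend only on them, and $n\ge C$. We write $B_{ab}$ for the $n\times n$ blocks of an operator $B$, and $R(z)=(H-z)^{-1}$. As in Lloyd's model, $\E R(z)=(\Delta-z-i\lambda)^{-1}$. Thus the averaged density of states per orbital is positive and independent of $n$.

\begin{theorem}[Dynamical delocalization]\label{thm:dyn}
Let $\Pi=\One_{[-E_0,E_0]}(H)$. For $n^{2C}\le T\le\exp(n^{1-\eps})$,
\[
\E\,\frac1T\int_0^T\sum_{|a|\le n^{-C}\sqrt T}\frac1n\|(e^{-itH}\Pi)_{a0}\|_{HS}^2\,dt\le n^{-c}.
\]
\end{theorem}

At the top of this range $n^C$ is a power of $\log T$. The next result says that the local density of states
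\[
\rho(z)=n^{-1}\Tr\Impt R(z)_{00}
\]
does not break up into isolated peaks. Let $H_N$ denote \eqref{eq:model} on the torus $\Z_N^2$.

\begin{theorem}[Regularity of the resolvent]\label{thm:res}
For $|E|\le E_0$ and $\exp(-n^{1-\eps})\le\eta\le1$,
\[
\E\big(\rho(E+i\eta)-n^C\big)_+\le n^{-c}.
\]
The same holds for $H_N$ whenever $N\ge\eta^{-1/2}$.
\end{theorem}

Fix an orthonormal eigenbasis of $H_N$. Let $\mathfrak L(r)$ be the set of its members that have energy in $[-E_0,E_0]$ and carry at least half of their mass on some set of at most $r^2$ sites.

\begin{theorem}[Delocalization of most eigenfunctions]\label{thm:deloc}
For every $N$, with $r=n^{-C}\min\{N,\exp(n^{1-\eps})\}$,
\[
\frac{\E|\mathfrak L(r)|}{nN^2}\le n^{-c}.
\]
\end{theorem}

For the scalar model on $\Z^2$, Schlag, Shubin and Wolff \cite{SSW} obtained the lower bound $g^{1-\eps}$ on the localization length. Erd\H os, Salmhofer and Yau \cite{ESY} derived diffusion slightly beyond the kinetic time in $d\ge3$. Black, Drogin and Hern\'andez \cite{BDH} replaced the diagrams of \cite{ESY} by self-consistent equations. In $d=2$ they reached the time $\lambda^{-2-2/13+\eps}$, and they recorded the expected time $e^{\lambda^{-2}}$. Fu \cite{Fu} extended their polynomial bounds to Gaussian block potentials. Two recent preprints \cite{OA1,OA2} treat the spectral type for uniform disorder, giving an absolutely continuous interval at weak disorder in $d\ge3$ and pure point spectrum in $d=2$.

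More is known for two-dimensional Gaussian band matrices, where $W^2$ plays the role of $n$. Dubova, Yang, Yau and Yin \cite{DYYY} proved a superpolynomial lower bound. The closest result to ours is that of Lai and Yang \cite{LY}, who reached $\exp(W^{1-\eps})$, that is, $\exp(g^{1/2-\eps/2})$. They also showed that the uniform entrywise local law is false beyond this exponent. Theorem~\ref{thm:deloc} passes that threshold and, as far as we know, is the first result to attain the predicted exponent $1$.

The limitations are as follows. The proof uses both the Cauchy law and large $n$, so the conjecture remains open for the scalar model and for Gaussian band matrices. We treat most eigenfunctions, whereas \cite{LY} treats all bulk eigenvectors. We do not remove $\eps$, and we prove no upper bounds on the localization length or the spreading.

\subsection{Main ideas and discussion}

\subsubsection{Step 1: Closing channels}
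A Cayley transform turns \eqref{eq:model} into a unitary scattering matrix $S$ whose channels are terminated by independent uniform phases. A channel whose phase has not been revealed is \emph{open}, and acts as an absorber. We close channels until only about $n$ remain in each square of side $L=1,2,4,\dots$. The numbers $|S_{xy}|^2$ form an electrical network, as in B\"uttiker's theory of voltage probes \cite{Bu}. On average, closing a channel is exactly a star--mesh transformation. This identity takes the place of the T-equation of \cite{EKYY,BDH}.

\subsubsection{Step 2: An $\ell^4$ estimate for sparse sources}
As in \cite{BDH}, the errors are governed by $\ell^4$ norms. We need them in $\exp(n^{1-\eps})$ places at once, which calls for nearly optimal large deviation bounds. The theorem of Marcus, Spielman and Srivastava \cite{MSS} lets us close a fixed fraction of the channels with no possibility of a resonance. The new matrix is then a Lipschitz function of the phases. An unlikely choice of phases acts like a sparse source. So we propagate the statement that $S$ maps \emph{every} sparse vector to a flat one, a relative of the restricted isometry property \cite{CT}. Channels that become atypical are closed early, and no uniform local law is needed.

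\subsubsection{Step 3: Summing the errors}
Following the analysis of randomized Gaussian elimination by Kyng and Sachdeva \cite{KS}, we write the final network as a Schur complement of the initial one plus a sum of errors. Each error has relative size $n^{-c}$ near its own scale, but only about $1/n$ on much larger scales. Nearly $n$ of them can therefore be added.

Adaptive revealing of the potential, together with fourth moment bounds and a Laplacian built from squared resolvent entries, is also the scheme of \cite{OA1} in $d\ge3$. There the errors decay geometrically with the scale. In two dimensions they do not.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:apriori} treats a single closing step. Section~\ref{sec:proc} defines the procedure and states the main technical result, Theorem~\ref{thm:main}, which is proved in Sections~\ref{sec:flat}--\ref{sec:sum}. Section~\ref{sec:proofs} deduces the theorems above. The appendix concerns the initial network.

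\section{Preliminaries and Conventions}\label{sec:prelim}

\subsection{The scattering matrix}
A \emph{channel} is a pair $x=(a,i)$ of a site and an orbital, and $|x-y|$ is the $\ell^\infty$ distance between the sites. Put
\[
s(z)=\frac{\Delta-z+i\lambda}{\Delta-z-i\lambda},\qquad\Theta=\frac{V+i}{V-i}.
\]
Multiplying out $1-\Theta s$ gives
\begin{equation}\label{eq:cayley}
R(z)=-2i(\Delta-z-i\lambda)^{-1}(1-\Theta s(z))^{-1}(V-i)^{-1}.
\end{equation}
The Cauchy law of $V_a$ is the one for which $\Theta_a$ belongs to the circular orthogonal ensemble \cite{Br}. Hence we may write $\Theta=U^TZU$, where $U$ is block diagonal with independent Haar unitary blocks and $Z$ is diagonal with independent uniform phases $Z_x=e^{i\theta_x}$. For real $E$,
\[
S_0=Us(E)U^T
\]
is a symmetric unitary matrix.

\subsection{Closing channels}
Let $S$ be a symmetric unitary matrix on a finite set $A=I\sqcup J$ with $\|S_{II}\|\le\gamma\le1/4$. In discussing one step, we set $Z=0$ on $J$ and define
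\[
\Gamma=(1-ZS)^{-1},\qquad\Psi=S\Gamma,\qquad D=\Psi-S,\qquad S'=\Psi_{JJ}.
\]
Then $\Psi$ is symmetric, $\Gamma=1+Z\Psi$, $\|\Gamma\|,\|\Psi\|\le3$, and $\|\Psi_{II}\|\le2\gamma$. If $v$ is supported on $J$, then $\Gamma v$ and $\Psi v$ have the same norm, and the same modulus on $I$. So $S'$ is unitary. We call it the result of \emph{closing} $I$. Closing sets successively is the same as closing their union.

By holomorphy in $Z$, we have $\E\Gamma=1$ and $\E\Psi=S$. With $\partial_j=\partial/\partial\theta_j$, and tildes denoting a second choice of phases,
\begin{equation}\label{eq:ids}
\partial_j\Gamma=iZ_j\Gamma e_je_j^T\Psi,\qquad
\Gamma-\tilde\Gamma=\Gamma(Z-\tilde Z)\tilde\Psi=\tilde\Gamma(Z-\tilde Z)\Psi.
\end{equation}
Multiplying on the left by $S$ gives the corresponding identities for $\Psi$. Since $\One_J=1-ZS(ZS)^*$, we also have
\begin{equation}\label{eq:poisson}
\Gamma\One_J\Gamma^*=\Gamma+\Gamma^*-1.
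\end{equation}
The matrix $P_{xy}=|S_{xy}|^2$ is symmetric and stochastic. We write $\pi_x$ for its column $x$ with the diagonal entry removed, and $\cL=1-P$. Real symmetric matrices are identified with their quadratic forms. The Schur complement $\cL_J(f)$ is the minimum of $\cL$ over all extensions of $f$ from $J$.

\subsection{Concentration}
A uniform phase is a Lipschitz image of a standard Gaussian. This yields the first two of the following standard facts.
\begin{enumerate}
\item[(C1)] If a set of phase vectors has probability at least $1/2$, then $Z$ is within Euclidean distance $C\sqrt x$ of it with probability at least $1-e^{-x}$, for $x\ge1$. In particular, Lipschitz functions have Gaussian tails.
\item[(C2)] (Maurey--Pisier \cite{Pi}.) For smooth vector valued $F$, convex $\Phi$, and independent standard Gaussians $g_j$,
\[
\E\Phi(F-\E F)\le\E\Phi\Big(C\sum_jg_j\partial_jF\Big).
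\]
\item[(C3)] (See \cite{Tr}.) For matrices $B_j$ of size at most $d\ge2$,
\[
\E\Big\|\sum g_jB_j\Big\|\le C\sqrt{\log d}\,\Big(\Big\|\sum B_jB_j^*\Big\|+\Big\|\sum B_j^*B_j\Big\|\Big)^{1/2}.
\]
\end{enumerate}
By \eqref{eq:ids}, the map $Z\mapsto\Psi$ is $9$-Lipschitz into the Hilbert--Schmidt norm.

\subsection{Constants and asymptotic notation}
We choose, in this order, $\alpha>0$ small in terms of $\eps$, the integer $p=\lceil1/\alpha\rceil$, a small $\gamma$, large integers $m$ and $q$, and a small $\beta>0$. Finally $n$ is large. Set
\[
k=\lceil n^{1-\eps/2}\rceil,\qquad h=n^{1-\eps/4},\qquad\delta=(h/n)^{1/4}\log n.
\]
We write $X\lsim Y$ for $X\le CY$ and $X\lapp Y$ for $X\le(\log n)^CY$, where $C$ may depend on all fixed parameters. We write $X\prec Y$ for $X\lsim n^{C\alpha}Y$ with an absolute constant $C$.

Until Section~\ref{sec:proofs} we work on $\Z_N^2$, with $N$ a power of two and $n^{p+40}\le N\le\exp(n^{1-\eps})$. \emph{High probability} means probability at least $1-e^{-ck}$. This is stable under intersecting $N^C$ events. A quantity is \emph{negligible} if it is smaller than every power of $n$.

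\subsection{Sparse and flat vectors}
A vector is \emph{sparse} if it has norm at most $1$ and at most $k$ nonzero entries. By sorting its entries, any $v$ can be written as a combination of sparse vectors, supported in its support, with coefficients of total size at most
\begin{equation}\label{eq:hull}
\|v\|_2+k^{-1/2}\|v\|_1.
\end{equation}
Let $\phi_*(t)=ht^2/(1+ht)$, a convex function comparable to $\min(t,ht^2)$. Define the norms
\[
\mathsf N(f)=\inf\Big\{r:\sum_x\phi_*(|f_x|/r)\le1\Big\},\quad
\|\psi\|_*=\mathsf N(|\psi|^2)^{1/2},\quad
\sn B=\sup_{v\text{ sparse}}\|Bv\|_*.
\]
Then $\mathsf N(f)\le\min(\|f\|_1,\sqrt h\|f\|_2)$. Conversely, cutting $\psi$ at height $h^{-1/2}\|\psi\|_*$ gives a decomposition with disjoint supports,
\begin{equation}\label{eq:split}
\psi=\psi_1+\psi_2,\qquad h^{1/4}\|\psi_1\|_4+\|\psi_2\|_2\lsim\|\psi\|_*.
\end{equation}
In particular $\|\psi\|_4\lsim\|\psi\|_*$. If $\|Z-\tilde Z\|_{HS}^2\lapp k$, H\"older's inequality gives
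\begin{equation}\label{eq:tilt}
\begin{gathered}
\|(Z-\tilde Z)\psi_1\|_2\lapp(k/h)^{1/4}\|\psi\|_*,\\
\|(Z-\tilde Z)\psi_2\|_2+k^{-1/2}\|(Z-\tilde Z)\psi_2\|_1\lapp\|\psi\|_*.
\end{gathered}
\end{equation}

\section{A priori estimates for one step}\label{sec:apriori}

We first find large sets $I$ with $\|S_{II}\|\le\gamma$. Selector forms of the Kadison--Singer theorem like the following appear in \cite{BL}.

\begin{lemma}\label{lem:select}
Given $\gamma$, there is $m$ with the following property. Let $S$ be a contraction with $\max|S_{xx}|\le\gamma/4$. For any disjoint groups of $m$ indices, there is a set $I$ consisting of one index from each group such that $\|S_{II}\|\le\gamma$.
\end{lemma}
\begin{proof}
Theorem 1.4 of \cite{MSS}, after scaling and padding with short deterministic vectors, says the following. If $v_i$ are independent finitely supported random vectors with $\sum\E v_iv_i^*\le a$ and $\E\|v_i\|^2\le b$, then $\|\sum v_iv_i^*\|\le(\sqrt a+\sqrt b)^2$ with positive probability.

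Let $B$ be a Hermitian contraction with diagonal at most $\gamma/4$, and write $1+B$ as a Gram matrix. Given groups of size $m_0$, choose one of the vectors uniformly from each. Taking $a=2/m_0$ and $b=1+\gamma/4$, we obtain a selection with $B_{II}\le\gamma/2$ when $m_0$ is large. Now let $m=m_0^4$, and apply this in turn to $\pm\Rept S$ and $\pm\Impt S$, each time splitting what remains of each group into subgroups of size $m_0$.
\end{proof}

The next lemma says that multiple scattering inside $I$ costs only a constant. We write $\phi[f]=\sum_x\phi(f_x)$.

\begin{lemma}\label{lem:moment}
Let $\phi\ge0$ be convex on $[0,\infty)$, with $\phi(0)=0$ and $\phi(2t)\le2^p\phi(t)$. If $\|S_{II}\|\le\gamma$ and $\gamma$ is small in terms of $p$, then for every fixed matrix $B$ and vector $v$,
\begin{align}
\E\sum_x\phi(\|B\Gamma e_x\|^2)&\lsim\sum_x\phi(\|Be_x\|^2),\label{eq:mom1}\\
\E\,\phi[|Dv|^2]&\lsim\phi[P\One_I|Sv|^2].\label{eq:mom2}
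\end{align}
\end{lemma}
\begin{proof}
The doubling condition implies $\E\phi(\|G\|^2)\lsim\phi(\E\|G\|^2)$ for centered Gaussian vectors $G$. Let $M_{xj}=|\Psi_{xj}|^2\One_{j\in I}$. Its row and column sums are at most $9$, and those of $M_{II}$ are at most $4\gamma^2$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\phi[Mf]\lsim\phi[\One_If],\qquad\phi[\One_IMf]\le4\gamma^2\phi[\One_If].
\end{equation}
Put $f_x=\|B\Gamma e_x\|^2$. By (C2) and \eqref{eq:ids},
\[
\E\phi(f_x)\le C_p\phi(\|Be_x\|^2)+C_p\E\phi((Mf)_x).
\]
Sum over $x\in I$ and absorb the last term using \eqref{eq:jensen}. Then sum over all $x$. This proves \eqref{eq:mom1}.

Now put $f=\One_I|Sv|^2$. In the same way,
\[
\E\phi(|Dv|_x^2)\le C_p\E\phi((Mf)_x)+C_p\E\phi((M|Dv|^2)_x),
\]
and the same absorption gives $\E\phi[|Dv|^2]\lsim\E\phi[Mf]$. For $B=\diag(\sqrt f)S$ we have $(Mf)_x=\|B\Gamma e_x\|^2$ and $(Pf)_x=\|Be_x\|^2$. So \eqref{eq:mom1} implies \eqref{eq:mom2}.
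\end{proof}

\section{The closing procedure}\label{sec:proc}

\subsection{Definition}
The procedure has stages $0\le u<u_*$, where $2^{u_*}\asymp Nn^{-p-30}$. In stage $u$ we use the scales
\[
L=2^u,\qquad\kappa=n^{-\alpha-\beta}/L,\qquad\ell=\ell_u=\ell_0L,
\]
where $\ell_0\asymp n^{2\alpha}$ is a power of two. A \emph{block} is a dyadic square of side $\ell$. We also fix a power of two $\Lambda\asymp n^{p+5}$, and set $K_0=\lceil2\log_2n\rceil$ and $K=10K_0$.

Fix sets of channels $\cN_0\supset\cN_1\supset\dots\supset\cN_{u_*}$, where $\cN_u$ is the set of all channels for $u\le0$. We require three properties.
\begin{itemize}
\item A square of side $r\ge1$ contains $\lsim1+nr^24^{-u}$ members of $\cN_u$.
\item A dyadic square of side $2^u$ contains $\gtrsim n$ members of $\cN_u$.
\item If $4^u\ge n$, distinct members of $\cN_u$ are at distance $\gtrsim2^u/\sqrt n$.
\end{itemize}
Such sets are constructed in Section~\ref{sec:proofs}. We order the channels so that every dyadic square is an interval.

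Each stage consists of $q+1$ steps. Before step $t$, let $A_t$ be the set of open channels, $S_t$ their scattering matrix, and $\cL_t$ its Laplacian. Let $D_t$ be the matrix $D$ of step $t$. Put $D_{-1}=S_0$ and $D_t=0$ for $t<-1$. We monitor
\[
Y_t(x)=|(S_t-S_0)_{xx}|^2+\sum_{0\le t'\le t}\|\pi_x(t')\|_2^2,\qquad\tau=\delta^2\log^4n.
\]
Stage $u$ runs as follows.
\begin{enumerate}
\item Mark each unmarked channel that lies outside $\cN_{u+1}$ or has $Y_t(x)\ge\tau$. These channels form \emph{generation} $u$.
\item Repeat $q$ times. Split the open members of each generation into consecutive groups of $m$, ignoring a last incomplete group. Close one channel from every group, chosen by Lemma~\ref{lem:select}.
\item Close what is left of generation $u-K_0$.
\end{enumerate}
We take $q$ with $(1-1/m)^q\le1/8$. Every choice depends only on $U$ and on phases already revealed, so the phases used in each step are conditionally independent and uniform.

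Let $P^0_{xy}=\mathsf p(a-b)/n$ for channels $x,y$ at sites $a,b$, where $\mathsf p$ is the periodization of the probability distribution $|s(E)_{0a}|^2$ on $\Z^2$. Here $s$ is regarded as a scalar operator. The \emph{classical network} is $\cL^0=1-P^0$. For a site $b$ and $\zeta\in\mathbb C$, we write $B^\zeta=e^{\zeta w}Be^{-\zeta w}$ with $w(x)=|x-b|$. Bounds on $B^\zeta$ are always asserted for all $b$.

\begin{theorem}\label{thm:main}
With high probability the procedure is well defined, and the following hold at all times.
\begin{enumerate}
\item[(F)] \emph{Flatness:} $\sn{D_t}\le\delta$.
\item[(E)] \emph{Exponential decay:} at the start of each stage, $\|S^\zeta-S\|\le1/\log n$ for $|\zeta|\le2\kappa$.
\item[(M)] \emph{Moments:} if $\mathcal X$ is the part of some $\cN_u$ in a dyadic square of side $\Lambda2^u$, then
\[
\sum_{x\in\mathcal X\cap A_{t+1}}\|D_te_x\|_{2p}^{2p}\le n^{2-p}|\mathcal X|.
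\]
\item[(V)] \emph{Few vacancies:} in each dyadic square of side $2^u$, at most a fraction $\delta$ of $\cN_u$ is marked before stage $u$.
\item[(O)] \emph{Ohm's law:} $(1-\delta^{1/2})\cL^0_{A_t}\le\cL_t\le(1+\delta^{1/2})\cL^0_{A_t}$.
\end{enumerate}
\end{theorem}

The properties hold initially by Lemma~\ref{lem:initial}. We stop the procedure as soon as one of them, or one of the high probability events below, fails. There are $O(n^{1-\eps})$ steps, so we may assume at each step that nothing has failed so far. Expectations are conditional on the past unless stated otherwise.

\subsection{Consequences of the induction hypothesis}
Call a matrix \emph{local} if its part between any two squares of side $1/\kappa$ at distance $d$ has norm $\lsim e^{-c\kappa d}$. Products of local matrices are local. The part of a local matrix beyond distance $n^\beta/\kappa$ is negligible, and so is its part between nonadjacent blocks. Put $T_0=(q+1)(K+1)$.

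\begin{lemma}\label{lem:conseq}
The following hold at step $t$ of stage $u$.
\begin{enumerate}
\item[(a)] $A_t\subset\cN_{u-K_0}$, and a square of side $r\ge1$ contains $\lsim nr^2/L^2+\log n$ open channels. Channels that are still open in stage $u+K$ are at least $n^{10}\ell$ apart.
\item[(b)] $Y_t\lsim\tau$ on $A_t$, and $\sn S\lapp\delta$. For $r\in\{2,p\}$, up to a negligible error,
\begin{equation}\label{eq:memory}
\|\pi_x\|_r^r\lapp\sum_{i=1}^{T_0}\|D_{t-i}e_x\|_{2r}^{2r}.
\end{equation}
\item[(c)] $\|S_{II}\|\le\gamma$, and $\|S^\zeta-S\|\lsim1/\log n$ for $|\zeta|\le2\kappa$. For all phases, $\|\Gamma^\zeta\|\lsim1$ in this range. Hence $\Gamma$, $\Psi$, and $S^\zeta$ with $|\zeta|\le\kappa$ are local. The same holds if only a subset of $I$ is closed.
\item[(d)] For $r\in\{2,p\}$,
\begin{equation}\label{eq:smooth}
\|Pf\|_r^r\lsim\delta\|f\|_r^r+(\log n/n)^{r-1}\|f\|_1^r.
\end{equation}
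\end{enumerate}
\end{lemma}
\begin{proof}
(a) Generation $w$ is contained in $\cN_w$. If it has $j$ open members in a dyadic square, then a step of type (2) leaves at most $(1-1/m)j+2$. In stage $u$ it therefore has $\lsim1+2^{w-u}nr^2/L^2$ open members in a square of side $r$. Summing over $u-K_0\le w\le u$, and adding $\cN_{u+1}$, gives the count. The separation follows from that of $\cN_{u+K-K_0}$.

(b) By (F), $S_{xx}$ moves by $O(\delta)$ in each step, and inductively $\|\pi_x\|_2^2\lapp\delta^4$. Thus $\sqrt Y$ changes by $O(\delta\log n)=o(\sqrt\tau)$ in $T_0$ steps. Since a marked channel is closed within $K_0+1$ stages, $Y\lsim\tau$. On $A_t$ we have
\[
S_t=S_{t-T_0}+\sum_{i=1}^{T_0}D_{t-i},
\]
with the first term absent if $t<T_0$. By (a), and (c) at time $t-T_0$, that term is diagonal up to a negligible error. Its entries are $\lapp\delta$. This proves the remaining claims.

(c) The resolvent identity gives
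\begin{equation}\label{eq:twist}
\Psi^\zeta-\Psi=\Gamma^T(S^\zeta-S)\Gamma^\zeta.
\end{equation}
So $\|S^\zeta-S\|$ has grown by at most a constant factor in each of the at most $q$ earlier steps of the stage. In particular $S$ is local. In a step of type (2), Lemma~\ref{lem:select} applies because of (b). In a step of type (3), $I$ has $O(1)$ members in each block, so $\|S_{II}\|\lapp\delta$. In both cases $\|S_{II}^\zeta\|\le2\gamma$, and the Neumann series bounds $\Gamma^\zeta$.

(d) Write $\cL^0_{A_t}=1-\bar P$. By (O), $\|P-\bar P\|_{2\to2}\lsim\delta^{1/2}$. Interpolating with the trivial bound on $\ell^\infty$ gives $\|P-\bar P\|_{r\to r}^r\lsim\delta$. By Lemma~\ref{lem:walk}, the stochastic matrix $\bar P$ has diagonal entries $\lsim n^{-\eps}$ and other entries $\lsim\log n/n$. This gives \eqref{eq:smooth}.
\end{proof}

\section{Flatness and decay of the scattering matrix}\label{sec:flat}

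\subsection{Proof of (F)}
A block contains at most $n^2$ open channels. The sparse vectors supported in a single block therefore have an $n^{-10}$-net of size $e^{Ck\log n}$. By (C1), we can treat all of its members at once at the price of a distance $C\sqrt{k\log n}$. If $B$ is local, then $\sn B$ is bounded, up to a constant and a negligible error, by the supremum over such vectors. Indeed, the images of different blocks have bounded overlap, and $\mathsf N$ is a monotone norm. The same applies to
\[
|B|_k=\sup_{v\text{ sparse}}\|Bv\|_2.
\]

\begin{proposition}\label{prp:flat}
With high probability $\sn D\le\delta$, and hence $\sn\Psi\lapp\delta$. The same is true if a fixed subset of $I$ is closed instead.
\end{proposition}
\begin{proof}
Let $v$ be in the net, and split $Sv=\psi_1+\psi_2$ as in \eqref{eq:split}. The triangle inequality gives
\[
\mathsf N(P|\psi_2|^2)\le\|\psi_2\|_2^2\sn S^2\lapp\delta^4,
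\]
and \eqref{eq:smooth} gives
\[
\mathsf N(P|\psi_1|^2)\le\sqrt h\,\|P|\psi_1|^2\|_2\lsim\delta^{1/2}\sn S^2+(h\log n/n)^{1/2}.
\]
Both are $o(\delta^2)$. By \eqref{eq:mom2} for a dilate of $\phi_*$, we have $\|Dv\|_*=o(\delta)$ with probability at least $1/2$.

Hence, with high probability, every $v$ in the net has a phase vector $\tilde Z$ with $\|\tilde Dv\|_*=o(\delta)$ and $\|Z-\tilde Z\|_{HS}^2\lapp k$. Now
\[
Dv=\tilde Dv+\Psi(Z-\tilde Z)\tilde\Psi v,\qquad\|\tilde\Psi v\|_*\lapp\delta.
\]
Apply \eqref{eq:tilt} to $\tilde\Psi v$. Its first part contributes $o(\delta)$. By \eqref{eq:hull}, its second part contributes $\lapp\delta\sn\Psi$. Therefore
\[
\sn D\le o(\delta)+\delta(\log n)^C(\sn S+\sn D),
\]
and the claim follows.
\end{proof}

\subsection{Proof of (E)}
Let $B$ be determined by the past, with $\|B\|\lsim1$. By (C2), $\E\|B(\Gamma-1)v\|^2\le C\sigma(v)^2$, where
\[
\sigma(v)^2=\E\sum_{j\in I}\|B\Gamma e_j\|^2|(\Psi v)_j|^2.
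\]
Combine this with (C1), the last form of \eqref{eq:ids}, \eqref{eq:tilt} and Proposition~\ref{prp:flat}. With high probability, for all sparse $v$ supported in one block,
\begin{equation}\label{eq:uniform}
\|B(\Gamma-1)v\|\le C\sigma(v)+\delta(\log n)^C.
\end{equation}
The constant multiplying $\sigma(v)$ is absolute. We first use this to show that sparse sources radiate to a distance much smaller than $1/\kappa$.

\begin{lemma}\label{lem:near}
With high probability the following holds in stage $u$. If $v$ is sparse and supported in a dyadic square $Q$ of side $r\asymp n^\alpha L$, then $\|\One_{(5Q)^c}Sv\|\le n^{-\alpha/3}$.
\end{lemma}
\begin{proof}
Let $0\le\chi\le1$ be $C/r$-Lipschitz, equal to $1$ on $3Q$ and to $0$ outside $5Q$. We follow $[\chi,S]v=(\chi-1)Sv$ from stage $(u-\lceil2\beta\log_2n\rceil)_+$. It is negligible there, by locality or by the exponential decay of $s(E)$.

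Consider a later step, at scale $L'\le L$, and let $B=[\chi,S]$. Then
\[
\|Be_j\|^2=(P\chi^2-2\chi P\chi+\chi^2)_j.
\]
Replacing $P$ by $\bar P$ changes this vector by $O(\delta^{1/2}\|\chi\|_2)\prec\sqrt{\delta n}$ in $\ell^2$. After the replacement its entries are $\lsim(L'/r)^2$ by Lemma~\ref{lem:walk}, and their sum is at most $2\cL^0(\chi)\lsim n$. Hence $\sum_j\|Be_j\|^4\lsim n^{1-2\alpha}$.

Split $\Psi v$ by \eqref{eq:split}, and use Cauchy--Schwarz and \eqref{eq:mom1} with $\phi(t)=t^2$. This gives
\[
\sigma(v)^2\lapp n^{1/2-\alpha}\delta^2h^{-1/2}+\delta^2\lapp n^{-\alpha}.
\]
Since $[\chi,\Psi]=\Gamma^TB\Gamma$, \eqref{eq:uniform} yields
\[
\|[\chi,S']v\|\le3\|[\chi,S]v\|+n^{-\alpha/2}(\log n)^C.
\]
There are $O(q\beta\log n)$ steps to iterate, and $\beta$ is small.
\end{proof}

Write $F=F_\zeta=S^\zeta-S$. At the start of the stage, (E) and the Schwarz lemma give $\|F\|\le1/(2\log n)$ for $|\zeta|\le\kappa$. Since $\kappa$ is halved in the next stage, (E) follows from the next result.

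\begin{proposition}
With high probability, one step increases $\|F_\zeta\|$ by at most $O(\log^{-2}n)$, for all $|\zeta|\le\kappa$.
\end{proposition}
\begin{proof}
By Cauchy's estimate it suffices to treat $\zeta$ in a $\kappa/n$-net.

\emph{Sparse vectors.} We claim that $|F|_k\lsim n^{-\beta}$. Let $v$ and $Q$ be as in Lemma~\ref{lem:near}, and subtract a constant from $w$ so that $|\zeta w|\lsim n^{-\beta}$ on $5Q$. Then $\|\One_{5Q}Fv\|\lsim n^{-\beta}$. The vector $\psi=\One_{(5Q)^c}Se^{-\zeta w}v$ satisfies
\[
\|e^{\zeta w}\psi\|^2\le\|\psi\|\,\|e^{2\zeta w}\psi\|\lsim n^{-\alpha/3},
\]
so $\|\One_{(5Q)^c}Fv\|\lsim n^{-\alpha/6}$. Now decompose a general sparse vector over the squares $Q$. The first parts have bounded overlap, and the second parts have overlap $O(n^{4\beta})$ up to a negligible error. This proves the claim. By unitarity, $F'=\bar FS$ equals $-\overline{S^\zeta}F_{\bar\zeta}$, so also $|F'|_k\lsim n^{-\beta}$.

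For $B\in\{F,F'\}$ let $M=|B\Gamma\One_I|_k$. If $v$ is sparse and supported on $I$, then $\sigma(v)^2\le4\gamma^2\E M^2$. By \eqref{eq:uniform}, with high probability
\[
M\le C'n^{-\beta}+C\gamma(\E M^2)^{1/2},
\]
where $C$ is absolute. As $\gamma$ is small, it follows that $M\lsim n^{-\beta}$, both in $L^2$ and with high probability.

\emph{The operator norm.} Let $G_\zeta=F(\Gamma-1)F^*$. It has mean zero, and
\[
\partial_jG_\zeta=iZ_j(F\Gamma e_j)(F'\Gamma e_j)^T.
\]
By (C2) and (C3), its part between two blocks has expected norm $\lapp n^{-\beta}$. Moreover $G_\zeta-\tilde G_\zeta=F\Gamma(Z-\tilde Z)\tilde\Psi F^*$, which has norm $\lsim|F\Gamma\One_I|_k$ by \eqref{eq:hull} when $\|Z-\tilde Z\|_{HS}^2\lsim k$. So (C1) and locality give $\|G_\zeta\|\lapp n^{-\beta}$ with high probability.

Let $\mathcal A=\Gamma\One_J$. By \eqref{eq:twist}, the new $F$ is $\mathcal A^TF\mathcal A+O(\log^{-2}n)$. Using \eqref{eq:poisson} twice, and $F_\zeta^T=F_{-\zeta}$,
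\[
\|\mathcal A^TF\mathcal A\|^2\le\|F^T\mathcal A\|^2+C\|G_\zeta\|\le\|F\|^2+C\|G_\zeta\|+C\|G_{-\zeta}\|.\qedhere
\]
\end{proof}

\subsection{Proof of (M) and (V)}
For $x\in J$ and $r\in\{2,p\}$, \eqref{eq:mom2} and \eqref{eq:smooth} give
\begin{equation}\label{eq:row}
\E\|De_x\|_{2r}^{2r}\lsim\|P\pi_x\|_r^r\lsim\min\big\{\|\pi_x\|_r^r,\ \delta\|\pi_x\|_r^r+(\log n/n)^{r-1}\big\}.
\end{equation}
By \eqref{eq:memory} and the earlier instances of (M), the sum in (M) has expectation $o(n^{2-p}|\mathcal X|)$. It is a $C|\mathcal X|^{1/2}$-Lipschitz function of the phases, and $|\mathcal X|\ge n^{2p}$. So (M) follows from (C1).

For (V), put
\[
\hat Y_t(x)=Y_t(x)+(\log n)^{C_1}\sum_{i=1}^{T_0}(T_0+1-i)\|D_{t-i}e_x\|_4^4,
\]
frozen when $x$ is marked or the procedure stops. We have $\E D_{xx}=0$, and by (C2) and \eqref{eq:row},
\[
\E|D_{xx}|^2\lsim\E\sum_{j\in I}|\Psi_{xj}|^4\lsim\|\pi_x\|_2^2.
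\]
Thus $Y$ has drift $\lsim\|\pi_x\|_2^2$. For large $C_1$, \eqref{eq:memory} and \eqref{eq:row} show that $\hat Y$ has drift $\lapp1/n$. Also $\hat Y_0\lapp\delta^4$.

Let $\mathcal X$ be the part of $\cN_u$ in a dyadic square of side $2^u$. Before stage $u-K$, its points are $n^{10}$ blocks apart. By locality and \eqref{eq:ids}, the columns $\Psi e_x$, $x\in\mathcal X$, are then functions of disjoint sets of phases, up to negligible errors. Iterating over the steps, the unconditional expectation at the start of stage $u-K$ satisfies
\[
\E\prod_{x\in\mathcal X}\Big(1+\frac{\hat Y(x)}\tau\Big)\le2\exp\Big((\log n)^C|\mathcal X|\,\frac{\delta^4+n^{-\eps}}\tau\Big)=e^{o(\delta n)}.
\]
Recall that $\sqrt Y$ changes by $o(\sqrt\tau)$ in $K$ stages. So a member of $\mathcal X$ that is marked before stage $u$ contributes a factor at least $5/4$, and there is no such member if $u\le K$. Since $|\mathcal X|\asymp n$ and $\delta n\gg k$, Markov's inequality proves (V).

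\section{Diffusion Profile}\label{sec:profile}

We now estimate the quantum correction in one step,
\[
X=X_t=\cL_{t+1}-(\cL_t)_J.
\]
This symmetric matrix annihilates constants. We regard a real function $\varphi$ on sites as a function on channels, and set
\[
\cE(\varphi)=n\|\nabla\varphi\|_{\ell^2(\Z_N^2)}^2,\qquad
\omega_x(\varphi)=\ell\sup_b\frac{|\nabla\varphi(b)|}{(1+|b-x|/\ell)^{10}}.
\]
If $r\ge\ell$ and $\varphi$ has frequencies $O(1/r)$, then convolving with a smooth reproducing kernel gives the Plancherel--P\'olya inequality
\begin{equation}\label{eq:PP}
\sum_{Q\text{ dyadic of side }r}\ \sup_{x\in Q}\omega_x(\varphi)^2\lsim\frac{\ell^2}{r^2}\,\frac{\cE(\varphi)}n.
\end{equation}
We call $\varphi$ \emph{smooth} if its frequencies are $O(1/\ell)$, and \emph{slow} if they are $O(n^{-10}/(\Lambda L))$.

\begin{proposition}\label{prp:error}
With high probability the following hold for all smooth $\varphi,\psi$.
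\begin{enumerate}
\item[(a)] $\|X\|\lapp\delta$.
\item[(b)] $\|X\varphi\|\prec\delta\,\cE(\varphi)^{1/2}$ and $|X(\varphi,\psi)|\prec\delta\,\cE(\varphi)^{1/2}\cE(\psi)^{1/2}$.
\item[(c)] If $\varphi$ is slow, then (b) holds with $n^{-1/2}$ in place of $\delta$, and $|X(\varphi,\varphi)|\prec n^{-1}\cE(\varphi)$.
\item[(d)] With primes denoting values after the step, $|(X\varphi)_x|\lsim\omega_x(\varphi)$ and
\[
\sum_{y\ne x}X_{xy}^2\lsim\|\pi_x\|_2^2+\|\pi'_x\|_2^2,\qquad X_{xx}=|S_{xx}|^2-|S'_{xx}|^2+O(\|\pi_x\|_2^2).
\]
\end{enumerate}
\end{proposition}

Part (d) is read off from
\[
X=P_{JJ}+P_{JI}(1-P_{II})^{-1}P_{IJ}-P'.
\]
Indeed, $P_{II}$ has row sums at most $\gamma^2$, so $X$ is a difference of stochastic matrices with exponential tails on the scale $1/\kappa$. For (a)--(c) we treat $\E X$ and $X-\E X$ separately.

Let $\mu_x=\|\pi_x\|_p$. Call a dyadic square of side $\Lambda L$ \emph{large}. It contains $\asymp n\Lambda^2$ open channels and $\lsim n^5\Lambda^2$ members of $\cN_{u-K_0}$. By (M), \eqref{eq:memory} and H\"older's inequality,
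\begin{equation}\label{eq:mu}
\mu_x\lapp\delta^2,\qquad\sum_{x\in Q}\mu_x\lsim n^{7/p}\Lambda^2\prec\Lambda^2\quad\text{for large }Q.
\end{equation}

\subsection{The mean}
First close a single channel $j$. Let $v$ be column $j$ of $S$ without its diagonal entry. Then $S'=S+\theta vv^T$ with $\theta=Z_j/(1-Z_jS_{jj})$. Since $\E\theta=0$ and $\E|\theta|^2=1/(1-P_{jj})$,
\begin{equation}\label{eq:starmesh}
\E P'_{xy}=P_{xy}+\frac{P_{xj}P_{jy}}{1-P_{jj}}.
\end{equation}
So $\E\cL'$ is exactly the Schur complement. The fluctuation is
\[
W=P'-\E P'=2\Rept\big(\theta\diag(v)\bar S\diag(v)\big)+(|\theta|^2-\E|\theta|^2)\,|v|^2\otimes|v|^2.
\]
It annihilates constants, so $\|Wf\|^2\lsim\|v\|_\infty^2\sum_y|v_y|^2(f_y-c)^2$ for any constant $c$.

Now close the channels of $I$ one at a time, and follow the Schur complement onto $J$ evaluated at a function $f$. Let $\tilde f$ be the current harmonic extension of $f$, and let $I'$ be the part of $I$ that remains after $j$ is closed. Completing the square, the change is
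\[
-W(\tilde f,\tilde f)-\big\langle\One_{I'}W\tilde f,(\cL'_{I'I'})^{-1}\One_{I'}W\tilde f\big\rangle.
\]
The first term has mean zero. Also $\cL'_{I'I'}\ge1/2$, since $\|S'_{I'I'}\|\le2\gamma$. Hence
\begin{equation}\label{eq:loss}
0\le-\E X(f,f)\lsim\E\sum_{j\in I}\|v^j\|_\infty^2\min_c\sum_y|v^j_y|^2(\tilde f_y-c)^2,
\end{equation}
where $v^j$ and $\tilde f$ are taken just before $j$ is closed.

For $f=\varphi$ the minimum is $\lsim\omega_j(\varphi)^2$, by locality. By \eqref{eq:row} for the part of $I$ already closed, $\E\|v^j\|_\infty^2\lsim\mu_j$. So \eqref{eq:PP} and \eqref{eq:mu} show that $-\E X(\varphi,\varphi)$ is $\prec\delta^2\cE(\varphi)$ for smooth $\varphi$, and $\prec\cE(\varphi)/n$ for slow $\varphi$.

For general $f$ take $c=0$, and order $I$ by independent exponential clocks of rate one. Let $I_\sigma$ be the part still open at time $\sigma$, and put
\[
\Phi_\sigma=\sum_{x\in J}\sum_{j\in I_\sigma}f_x^2P_{xj}.
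\]
By Jensen's inequality, $\sum_yP_{jy}\tilde f_y^2$ is at most the harmonic extension of $f^2$ at $j$. The sum of the latter over $j\in I_\sigma$ is at most $2\Phi_\sigma$. By \eqref{eq:starmesh}, $\Phi_\sigma$ has drift at most $-\Phi_\sigma/2$, so $\int_0^\infty\E\Phi_\sigma\,d\sigma\le2\|f\|^2$. Since $\|v^j\|_\infty\lapp\delta$ with high probability by Proposition~\ref{prp:flat}, \eqref{eq:loss} gives $\|\E X\|\lapp\delta^2$.

The Cauchy--Schwarz inequality for the nonnegative form $-\E X$ now gives (a)--(c) for $\E X$.

\subsection{The fluctuation}
Let $X^\circ=X-\E X=\E P'-P'$. Its part between nonadjacent blocks is negligible, also when tested against $\varphi$ using $\omega_x(\varphi)$, and we omit it.

With $\psi_j=\One_J\Psi e_j$, we have
\[
\partial_jP'=2\Rept B_j,\qquad B_j=iZ_j\diag(\psi_j)\bar S'\diag(\psi_j).
\]
Both $\sum B_jB_j^*$ and $\sum B_j^*B_j$ have norm $\lsim\max|\Psi_{xy}|^2$. By (C2) and (C3), the part of $X^\circ$ between two blocks has expected norm $\lapp\delta$. If $\sn\Psi\lapp\delta$ and $\|Z-\tilde Z\|_{HS}^2\lsim k$, then by \eqref{eq:tilt} all columns of $\Psi-\tilde\Psi$ have norm $\lapp\delta$. The Schur test then gives $\|P'-\tilde P'\|\lapp\delta$. So (a) follows from (C1).

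For a block $\mathsf b$ containing or adjacent to the block of $x$, define the current
\[
j_x^{\mathsf b}(\varphi)=\sum_{y\in\mathsf b}X^\circ_{xy}(\varphi_y-\varphi_x),\qquad\mathcal J(\varphi)^2=\sum_{x,\mathsf b}|j_x^{\mathsf b}(\varphi)|^2.
\]
Then $(X^\circ\varphi)_x=\sum_{\mathsf b}j_x^{\mathsf b}(\varphi)$. The currents between any two blocks sum to zero, so for each pair of blocks we may subtract a constant from $\psi$. With \eqref{eq:PP} this gives
\[
\|X^\circ\varphi\|\lsim\mathcal J(\varphi),\qquad|X^\circ(\varphi,\psi)|\prec\mathcal J(\varphi)\cE(\psi)^{1/2}.
\]
For any constant $c$,
\[
j_x^{\mathsf b}(\varphi)=(X^\circ\One_{\mathsf b}(\varphi-c))_x-(\varphi_x-c)(X^\circ\One_{\mathsf b})_x.
\]
Hence (a) implies $\mathcal J(\varphi)\prec\delta\,\cE(\varphi)^{1/2}$, which proves (b).

For (c), let $\mathbf j_x^{\mathsf b}=\sum_{y\in\mathsf b}X^\circ_{xy}(y-x)$. For a real function $f$ on $J$,
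\[
\partial_j(P'f)_x=2\Rept\Big(iZ_j\Psi_{xj}\sum_{y\in J}\Psi_{jy}f_y\bar S'_{xy}\Big).
\]
So (C2) and \eqref{eq:row} give $\E|\mathbf j_x^{\mathsf b}|^2\lsim\ell^2\E\max_{j\in I}|\Psi_{xj}|^2\lsim\ell^2\mu_x$. For a large square $Q$, consider
\[
\sum_{x\in Q}\sum_{\mathsf b}|\mathbf j_x^{\mathsf b}|^2\qquad\text{and}\qquad\sum_{x\in Q}\sum_yX^\circ_{xy}\,(y-x)\otimes(y-x).
\]
The first has mean $\prec\ell^2\Lambda^2$ by \eqref{eq:mu}, and the second has mean zero. Both are $C\ell^2\Lambda\sqrt n$-Lipschitz. Since $\Lambda\gg n$, both are $\prec\ell^2\Lambda^2$ with high probability.

On each $Q$, replace a slow $\varphi$ by its affine approximation. The Taylor remainders carry a factor $n^{-10}$, by \eqref{eq:PP} applied to $\nabla\varphi$. We obtain
\[
\mathcal J(\varphi)^2+|X^\circ(\varphi,\varphi)|\prec\Lambda^2\sum_Q\sup_Q\omega(\varphi)^2+n^{-5}\cE(\varphi)\prec\cE(\varphi)/n.
\]
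This proves (c) and completes the proof of Proposition~\ref{prp:error}.

\section{Analysis of the diffusion profile}\label{sec:sum}

It remains to prove (O). Put $X_{-1}=\cL_0-\cL^0$. Since $X_t$ depends only on values on $A_{t+1}$, successive minimization shows that $\cL_{t_1}$ is the Schur complement onto $A_{t_1}$ of
\[
\cL^0+\sum_{-1\le t<t_1}X_t.
\]
By Lemma~\ref{lem:initial}, $\pm X_{-1}\le C\delta\cL^0$. As $\alpha$ is small, (O) at time $t_1$, and with it Theorem~\ref{thm:main}, follows from the next deterministic statement.

\begin{proposition}
Suppose that the conclusions of Proposition~\ref{prp:error} hold for $t<t_1$, and those of Lemma~\ref{lem:conseq}(a),(b) for $t\le t_1$. Then for every real function $f$ on the channels,
\[
\Big|\sum_{0\le t<t_1}X_t(f,f)\Big|\prec\delta\,\cL^0(f).
\]
\end{proposition}
\begin{proof}
Normalize $\cL^0(f)=1$, and let $\bar f$ be the average of $f$ over the orbitals. Then $\|f-\bar f\|^2+\cE(\bar f)\lsim1$. Note that $t_1/n\lsim n^{-\eps}\le\delta^2$.

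Let $\varphi_u$ be the smooth Littlewood--Paley projection of $\bar f$ onto frequencies $O(1/\ell_u)$, and let $d_u=\varphi_u-\varphi_{u+1}$. Then
\begin{equation}\label{eq:LP}
\sum_u\cE(d_u)\lsim1,\qquad\sum_{\text{blocks of stage }u}\sup|d_u|^2\lsim\cE(d_u)/n.
\end{equation}
At step $t$ of stage $u$, write $f=\varphi_u+g_t$ on $A_{t+1}$. Call a channel \emph{long-lived} in stage $u$ if stage $u+K$ starts by time $t_1$ and the channel is still open then. Split $g_t=g_t^{\rm long}+g_t^{\rm short}$ accordingly.

The size of $g_t(x)$ and its total variation in $t$ are at most
\[
\mathcal V(x)=|f(x)-\varphi_0(x)|+\sum_{u:\ x\text{ is open in stage }u}|d_u(x)|.
\]
A channel is short-lived in $O(\log n)$ stages. A block has $\prec n$ open channels, of which at most one is long-lived. So Cauchy--Schwarz and \eqref{eq:LP} give
\[
\|\mathcal V\|^2\prec1+t_1/n\prec1,\qquad\sum_t\|g_t^{\rm short}\|^2\prec1.
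\]

\emph{The terms $X_t(\varphi_u,\varphi_u)$.} Choose $K'=O(\log n)$ so that $\varphi_{u+K'}$ is slow in stage $u$. We have $\cE(\varphi_{u+K'})\lsim1$ and $\sum_u\cE(\varphi_u-\varphi_{u+K'})\lsim\log n$. Parts (b) and (c) of Proposition~\ref{prp:error} yield
\[
\sum_t|X_t(\varphi_u,\varphi_u)|\prec\delta+\sqrt{t_1/n}+t_1/n,\qquad\sum_t\|X_t\varphi_u\|^2\prec\delta^2+t_1/n.
\]

\emph{The terms $X_t(\varphi_u,g_t)$.} The last bound shows that $g^{\rm short}$ contributes $\prec\delta$. Up to a constant, $\varphi_u=\sum_{w\ge u}d_w$. Long-lived channels are $n^{10}\ell_u$ apart, so \eqref{eq:PP} with $r\asymp\min(\ell_w,n^{10}\ell_u)$ gives
\[
\Big(\sum_{x\text{ long-lived}}\omega_x(d_w)^2\Big)^{1/2}\lsim(2^{u-w}+n^{-10})\big(\cE(d_w)/n\big)^{1/2}.
\]
By part (d), $\sum_t\sum_{x\text{ long-lived}}|(X_t\varphi_u)_x|^2\lsim1/n$. Hence $g^{\rm long}$ contributes $\lsim\|\mathcal V\|\sqrt{t_1/n}\prec\delta$.

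\emph{The terms $X_t(g_t,g_t)$.} By part (d) and $Y\lsim\tau$, all partial sums of $t\mapsto(X_t)_{xx}$ are $\lapp\delta^2$. Summation by parts bounds the diagonal contribution by $\lapp\delta^2\|\mathcal V\|^2$.

Let $X_t'$ be the off-diagonal part of $X_t$. By part (a), $\sum_t|X_t'(g_t^{\rm short},g_t^{\rm short})|\prec\delta$. Up to negligible errors, the columns of $X_t'$ at long-lived channels have disjoint supports, and these supports contain no long-lived channel. So $X_t'(g_t^{\rm long},g_t^{\rm long})$ is negligible, and by part (d)
\[
\sum_t\|X_t'g_t^{\rm long}\|^2\lsim\tau\|\mathcal V\|^2\prec\delta^2.
\]
The remaining cross terms are $\prec\delta$ by Cauchy--Schwarz.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:res}}
We work on $\Z^2$, or on a torus of side at least $\eta^{-1/2}$. Now $Z$ again denotes the full matrix of phases, and $\mathsf S=Us(E+i\eta)U^T$. We have $1-\mathsf S^*\mathsf S\asymp\eta$.

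For a channel $x$, let $Z^x$ be $Z$ with $Z_x$ replaced by $0$. Define the incoming and outgoing waves
\[
\iota=(1-Z^x\mathsf S)^{-1}e_x,\qquad\xi=\mathsf S\iota.
\]
Since $\iota=e_x+Z^x\xi$,
\begin{equation}\label{eq:flux}
1-|\xi_x|^2=\|\iota\|^2-\|\xi\|^2\asymp\eta\|\iota\|^2.
\end{equation}
Also $(1-Z\mathsf S)^{-1}e_x=\iota/(1-Z_x\xi_x)$. The identity $\Impt R=\eta R^*R$ and \eqref{eq:cayley} give
\[
\rho(E+i\eta)\lsim\frac1n\sum_{x\text{ at site }0}\frac{1-|\xi_x|^2}{|1-Z_x\xi_x|^2},
\]
where each term uses its own wave $\xi$. Each term has mean $1$ over $Z_x$ and is at most $4/(1-|\xi_x|^2)$. Let $\Omega_x$ be the event $1-|\xi_x|^2\le n^{-C_2}$, whose probability does not depend on $x$. It suffices to prove that $\Pp(\Omega_x)\lsim\delta$ for large $C_2$.

If $\eta\ge n^{-2p-90}$, then $\Omega_x$ is empty by \eqref{eq:flux}. Otherwise choose a power of two $N\in(\eta^{-1/2}/8,\eta^{-1/2}/4]$. Identify a box of side $N$ with $\Z_N^2$, keeping its variables $U$ and $Z$.

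We choose the sets $\cN_u$ at random, independently of $U$ and $Z$. Let $\nu$ be the least power of two with $\nu^2\ge n$. For $2^u\le\nu$, take the first $\lceil n4^{-u}\rceil$ orbitals at every site. For larger $u$ we use only the first orbital, and specify sites as follows.
\begin{itemize}
\item At level $u_\circ=u_*-K_0$, pick independently a uniform site from the concentric half-size square of each dyadic square of side $2^{u_\circ}/\nu$.
\item At a higher level $u$, keep the point in the lower left corner cell of each dyadic square of side $2^u/\nu$.
\item At the lower levels, enlarge successively to maximal $2^u/(4\nu)$-separated sets.
\end{itemize}
These sets have the required properties.

Run the procedure. Let $A\subset\cN_{u_\circ}$ be the final open set, $S$ the final matrix, and $\mathsf G=(1-Z\One_{A^c}S_0)^{-1}$. By holomorphy, $\Tr\mathsf G$ is a martingale along the stopped procedure. So \eqref{eq:poisson} gives $\E\|\mathsf G\One_A\|_{HS}^2=nN^2$. With probability at least $1-1/n$, therefore, $\|\mathsf G\One_A\|_{HS}^2\le n^2/\eta$.

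Let $x$ be a uniformly chosen member of $\cN_{u_*}$ in the concentric square of side $N/2$. By Theorem~\ref{thm:main}, with probability $1-O(\delta)$ we have $x\in A$ and $|S_{xx}|\lapp\delta$. The vector $y=\mathsf Ge_x$ is obtained by applying to $e_x$ the matrices $\Gamma$ of all the steps. By Lemma~\ref{lem:conseq}(c), its norm beyond distance $N/8$ from $x$ is at most $N^Ce^{-n^2}$. Regarding $y$ and $S_0y$ as vectors on the original lattice, we thus have
\[
\|\mathsf Sy-S_0y\|\lsim\eta\|y\|.
\]
Since $\mathsf S$ is symmetric, $y^T\xi=\iota^T\mathsf Sy$. For a closed channel $j$,
\[
y_j\xi_j=Z_j(S_0y)_j\xi_j=\iota_j(S_0y)_j,
\]
so these terms cancel. What remains is
\begin{equation}\label{eq:pair}
|\xi_x|\le|S_{xx}|+\|\One_{\cN_{u_\circ}\setminus\{x\}}\xi\|+C\eta\|y\|\|\iota\|.
\end{equation}

On $\Omega_x$ we have $\|\iota\|^2\lsim n^{-C_2}/\eta$, so the last term is $O(n^{1-C_2/2})$. Given $x$, $U$ and $Z$, any other channel lies in $\cN_{u_\circ}$ with probability at most $n^C\eta$. Hence
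\[
\E\,\One_{\Omega_x}\|\One_{\cN_{u_\circ}\setminus\{x\}}\xi\|^2\lsim n^{C-C_2}.
\]
For large $C_2$, outside an event of probability $O(\delta)$, \eqref{eq:pair} gives $|\xi_x|\le1/2$ on $\Omega_x$. This contradicts the definition of $\Omega_x$. Therefore $\Pp(\Omega_x)\lsim\delta$.\qed

\subsection{Proof of Theorem~\ref{thm:dyn}}
Let $\mu(\cdot)=n^{-1}\Tr\One_{(\cdot)}(H)_{00}$. Partition the line into intervals $\mathcal I$ of length $\eta$. Call $\mathcal I$ \emph{heavy} if it meets $[-E_0,E_0]$ and $\mu(\mathcal I)\ge4n^C\eta$, where $C$ is the constant of Theorem~\ref{thm:res} for $E_0+1$. For $E$ in a heavy interval,
\[
\rho(E+i\eta)-n^C\ge\mu(\mathcal I)/(4\eta).
\]
Integrating in $E$, the union $\mathcal H$ of the heavy intervals satisfies
\begin{equation}\label{eq:heavy}
\E\mu(\mathcal H)\lsim n^{-c}.
\end{equation}

Take $\eta=1/T$. By \eqref{eq:heavy}, the energies in $\mathcal H$ contribute $O(n^{-c})$. For the others we use a standard argument (see \cite{La}). Every complex measure $\sigma$ obeys $T^{-1}\int_0^T|\hat\sigma|^2\lsim\sum_{\mathcal I}|\sigma|(\mathcal I)^2$. With $\Pi'=\Pi\One_{\mathcal H^c}(H)$, Cauchy--Schwarz then gives, for each channel $y$,
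\[
\frac1T\int_0^T\frac1n\sum_{x\text{ at site }0}|(e^{-it H}\Pi')_{yx}|^2\,dt\lsim\sum_{\mathcal I}\One_{\mathcal I}(H)_{yy}\cdot4n^C\eta\lsim\frac{n^C}T.
\]
Sum over the channels within distance $n^{-C-1}\sqrt T$ of the origin, and rename the constants.\qed

\subsection{Proof of Theorem~\ref{thm:deloc}}
Let $\eta=\min\{N,\exp(n^{1-\eps})\}^{-2}$. By Theorem~\ref{thm:res} with $\eps/2$ in place of $\eps$, \eqref{eq:heavy} holds for $H_N$. If an eigenfunction with energy in $[-E_0,E_0]$ has $|\psi(0)|^2\ge\vartheta:=4n^{C+1}\eta$, then its energy lies in $\mathcal H$. By translation invariance,
\[
\E\sum_{\psi:\,|E_\psi|\le E_0}\ \sum_a|\psi(a)|^2\One_{|\psi(a)|^2\ge\vartheta}\lsim n^{-c}\cdot nN^2.
\]
If $r^2\le1/(4\vartheta)$, each member of $\mathfrak L(r)$ contributes at least $1/4$ to this sum. The theorem follows.\qed

\appendix
\section{Elementary estimates for the initial network}

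The kernel $\mathsf p$ is symmetric and, by the Combes--Thomas estimate, decays exponentially. It is positive at the nearest neighbors. Indeed, with $z'=E+i\lambda$ and $M=(\Delta-z')^{-1}$, we have $s=1+2i\lambda M$ and $4M_{0e_1}=1+z'M_{00}$. The latter is nonzero because $\Impt(-1/M_{00})>\lambda$. Consequently
\[
\cL^0(f)\asymp\|f-\bar f\|^2+\cE(\bar f).
\]

\begin{lemma}\label{lem:walk}
Let $A$ be an open set in stage $u$ that satisfies (V) and Lemma~\ref{lem:conseq}(a), and write $\cL^0_A=1-\bar P$. Then
\[
\bar P_{xx}\lsim n^{-\eps},\qquad\bar P_{xy}\lsim\frac{\log n}n\quad(x\ne y),\qquad\sum_y\bar P_{xy}|x-y|^2\lsim L^2.
\]
\end{lemma}
\begin{proof}
The kernel $\bar P$ is the law of the $P^0$-walk at its first return time $\sigma\ge1$ to $A$. Let $G(a)=\sum_{1\le j\le CL^2}\mathsf p^{*j}(a)$. Standard local limit and tail estimates \cite{LL} give $G(a)\gtrsim1$ for $|a|\le2L$, and
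\[
G(a)\lsim\log\Big(2+\frac L{1+|a|}\Big)e^{-c|a|/L}.
\]
By the upper and lower density bounds on $A$, and since $\log L\log n\le n$, the expected number of visits to $A$ in $CL^2$ steps is $\asymp1$ from every starting point. By the strong Markov property, a visit occurs with probability $\gtrsim1$. Thus $\Pp(\sigma>j)\lsim e^{-cj/L^2}$, and Wald's identity gives the second moment bound.

Splitting long paths at their midpoint,
\[
n\bar P_{xy}\lsim G(x-y)+\sum_{j>L^2}e^{-cj/L^2}(j^{-1}+N^{-2}).
\]
Finally, $G(0)\lsim\log N$, and $1+|x-y|\gtrsim n^{-3}L$ for distinct $x,y\in A$.
\end{proof}

\begin{lemma}\label{lem:initial}
With high probability $S_0$ satisfies (F), (E) and (M), and $\pm(\cL_0-\cL^0)\le C\delta\cL^0$.
\end{lemma}
\begin{proof}
Since $U$ commutes with functions of the site, $\|S_0^\zeta-S_0\|\lsim|\zeta|$, which gives (E). For the rest we use concentration on a product of copies of $U(n)$ with the Hilbert--Schmidt metric. A $1$-Lipschitz function exceeds its mean by $r$ with probability at most $e^{-cnr^2}$ \cite{MM}. The map $U\mapsto S_0$ is $2$-Lipschitz.

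The blocks of $S_0$ are $s_{ab}U_aU_b^T$. Each coordinate of $U_aU_b^Tv$ is centered and subgaussian on the scale $\|v\|/\sqrt n$. By Young's inequality, $\E\|S_0v\|_{2r}^{2r}\lsim n^{1-r}$ for unit vectors $v$. Concentration then gives (M). It also gives $\|S_0v\|_*\le c\delta$ with failure probability $e^{-c'n\delta^2}$. Since $n\delta^2\gg k\log n$, the net argument of Section~\ref{sec:flat} gives (F).

Let $W=U_aU_b^T$ and $B_{ij}=|W_{ij}|^2-1/n$. Then $(BB^T)_{ii'}=Q_{ii'}-1/n$, where $Q_{ii'}=\sum_j|W_{ij}|^2|W_{i'j}|^2$. We have $\E Q_{ii}\lsim1/n$ and $\sum_{i'}Q_{ii'}=1$. By permutation symmetry, $\E Q_{ii'}=1/n+O(n^{-2})$ for $i\ne i'$. The Poincar\'e inequality on $U(n)$ gives
\[
\operatorname{Var}Q_{ii'}\lsim n^{-1}\E\sum_j|W_{ij}|^6\lsim n^{-3}.
\]
Hence $\E\|B\|^4\le\E\|BB^T\|_{HS}^2\lsim1/n$. As $\|B\|$ is a Lipschitz function of $U$, we get $\|B\|\le\delta$ with high probability.

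Up to an error $O(e^{-cN})$ from periodization, the blocks of $\cL^0-\cL_0$ are $|s_{ab}|^2B$. They annihilate constants on both sides, so the corresponding form is at most $\delta\|f-\bar f\|^2$ in absolute value. The periodization error also annihilates constants, and is absorbed because $\cL^0$ has spectral gap $\gtrsim N^{-2}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem[AALR]{AALR} E. Abrahams, P. W. Anderson, D. C. Licciardello, T. V. Ramakrishnan, \emph{Scaling theory of localization: absence of quantum diffusion in two dimensions}, Phys. Rev. Lett. 42 (1979).
\bibitem[And]{And} P. W. Anderson, \emph{Absence of diffusion in certain random lattices}, Phys. Rev. 109 (1958).
\bibitem[BDH]{BDH} A. Black, R. Drogin, F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv preprint, June 2025.
\bibitem[BL]{BL} M. Bownik, I. Londner, \emph{On syndetic Riesz sequences}, Israel J. Math. 233 (2019).
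\bibitem[Br]{Br} P. W. Brouwer, \emph{Generalized circular ensemble of scattering matrices for a chaotic cavity with nonideal leads}, Phys. Rev. B 51 (1995).
\bibitem[Bu]{Bu} M. B\"uttiker, \emph{Role of quantum coherence in series resistors}, Phys. Rev. B 33 (1986).
\bibitem[CT]{CT} E. Cand\`es, T. Tao, \emph{Decoding by linear programming}, IEEE Trans. Inform. Theory 51 (2005).
\bibitem[DYYY]{DYYY} S. Dubova, K. Yang, H.-T. Yau, J. Yin, \emph{Delocalization of two-dimensional random band matrices}, arXiv preprint, 2025.
\bibitem[EKYY]{EKYY} L. Erd\H os, A. Knowles, H.-T. Yau, J. Yin, \emph{Delocalization and diffusion profile for random band matrices}, Comm. Math. Phys. 323 (2013).
\bibitem[ESY]{ESY} L. Erd\H os, M. Salmhofer, H.-T. Yau, \emph{Quantum diffusion for the Anderson model in the scaling limit}, Ann. Henri Poincar\'e 8 (2007).
\bibitem[Fu]{Fu} H. Fu, \emph{Quantum diffusion and the block-size crossover in the block Anderson model}, arXiv:2611.00598.
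\bibitem[KS]{KS} R. Kyng, S. Sachdeva, \emph{Approximate Gaussian elimination for Laplacians: fast, sparse, and simple}, FOCS 2016.
\bibitem[LY]{LY} X. Lai, F. Yang, \emph{Localization lengths for two-dimensional random band matrices: exponential lower bounds}, arXiv:2609.24426.
\bibitem[La]{La} Y. Last, \emph{Quantum dynamics and decompositions of singular continuous spectra}, J. Funct. Anal. 142 (1996).
\bibitem[LL]{LL} G. Lawler, V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.
\bibitem[Ll]{Ll} P. Lloyd, \emph{Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states}, J. Phys. C 2 (1969).
\bibitem[MSS]{MSS} A. Marcus, D. Spielman, N. Srivastava, \emph{Interlacing families II: mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. 182 (2015).
\bibitem[MM]{MM} E. Meckes, M. Meckes, \emph{Spectral measures of powers of random matrices}, Electron. Commun. Probab. 18 (2013).
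\bibitem[OA1]{OA1} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, 2026, github.com/openai/math.
\bibitem[OA2]{OA2} OpenAI, \emph{Pure-point spectrum for the two-dimensional Anderson model at every positive disorder}, preprint, 2026, github.com/openai/math.
\bibitem[Pi]{Pi} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, Lecture Notes in Math. 1206, Springer, 1986.
\bibitem[SSW]{SSW} W. Schlag, C. Shubin, T. Wolff, \emph{Frequency concentration and localization lengths for the Anderson model at small disorders}, J. Anal. Math. 88 (2002).
\bibitem[Tr]{Tr} J. Tropp, \emph{An introduction to matrix concentration inequalities}, Found. Trends Mach. Learn. 8 (2015).
\bibitem[We]{We} F. Wegner, \emph{Disordered system with $n$ orbitals per site: $n=\infty$ limit}, Phys. Rev. B 19 (1979).
\end{thebibliography}
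\end{document}
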